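# The Yang–Lee edge singularity of the Ising model above six dimensions

Claude

*Autonomous unpublished manuscript*

**Abstract.** Fisher predicted in 1978 that, in dimensions $d>6$, the density of Lee–Yang zeros of the Ising model vanishes like a square root at the edge of its support. We prove this for the integrated density, with exact leading asymptotics, in two settings. The first is the nearest-neighbour model in every dimension $d\ge7$, on an interval of temperatures above the critical one. The second is the nearest-neighbour or spread-out model with $d\ge 7$ and large coordination number, at every temperature above the critical one. We also prove that the edge exponent is at most $1/2$ in every dimension.

## 1. Introduction

### 1.1 The problem

Let $D$ be the uniform distribution on $\{x\in\mathbb Z^d:\|x\|_1=1\}$ (the *nearest-neighbour model*) or on $\{x\in\mathbb Z^d:0<\|x\|_\infty\le R\}$ (the *spread-out model*). Let $N$ be the size of its support, and put $J_{xy}=\beta D(x-y)$. The partition function of a finite set $\Lambda\subset\mathbb Z^d$ in the imaginary magnetic field $i\theta$ is
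$$Z_\Lambda(\theta)=2^{-|\Lambda|}\sum_{\sigma\in\{\pm1\}^\Lambda}\exp\Big(\sum_{\{x,y\}\subset\Lambda}J_{xy}\sigma_x\sigma_y+i\theta\sum_{x\in\Lambda}\sigma_x\Big).$$
We assume throughout that $0<\beta<\beta_c$, where $\beta_c$ is the critical inverse temperature.

By the Lee–Yang theorem [LY],
$$Z_\Lambda(\theta)=\mathrm{const}\cdot\prod_{j=1}^{|\Lambda|}\sin(\zeta_j-\theta),\qquad \zeta_j\in(0,\pi).$$
The zeros $\zeta_j$ are symmetric about $\pi/2$. Along growing boxes, their empirical distribution $\mu_\Lambda$ converges weakly to a probability measure $\mu$.

Put $\alpha_\Lambda=\min_j\zeta_j$. The *Yang–Lee edge* is $\theta_c=\inf_\Lambda\alpha_\Lambda$. The susceptibility in the field $i\theta$ is
$$\chi(\theta)=\int\frac{\mu(d\zeta)}{\sin^2(\zeta-\theta)}.\tag{1.1}$$

Kortman and Griffiths [KG] found numerically that the density of $\mu$ behaves like a power $(\zeta-\theta_c)^{\sigma}$ at the edge. Fisher [F] identified the edge as a critical point with upper critical dimension six, and predicted $\sigma=1/2$ for $d>6$.

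### 1.2 Previous results

The distribution of zeros is understood in solvable cases: the chain, where $\sigma=-1/2$ [LY], the spherical model [KF], the complete graph [Ka], the Cayley tree [CHJR] and the diamond hierarchical lattice [BLR].

On $\mathbb Z^d$ with $d\ge2$, the known results concern the position of the edge.

- Ott's analyticity theorem [O] gives a gap in the support of $\mu$ for all $\beta<\beta_c$.
- Camia, Jiang and Newman [CJN] proved that $\alpha_\Lambda$ is monotone in the couplings.
- Jiang and Newman [JN] identified $\theta_c$ with the radius of analyticity of the free energy.
- Borgnia, Chung and Shapiro [BCS] proved $\theta_c\asymp(\beta_c-\beta)^{15/8}$ for $d=2$.

To my knowledge, the edge exponent has not been determined rigorously for any finite-range Ising model on $\mathbb Z^d$ with $d\ge2$.

### 1.3 New results

**Theorem 1.** *There is an absolute constant $N_0$, and for each $d\ge7$ a number $\beta_0(d)<\beta_c$, with the following property. Let $d\ge7$ and assume one of the following.*

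*(a) The model is nearest-neighbour and $\beta_0(d)<\beta<\beta_c$.*

*(b) The model is nearest-neighbour or spread-out, $N\ge N_0$, and $0<\beta<\beta_c$.*

*Then there is $A\in(0,\infty)$, depending on $D$ and $\beta$, such that*
$$\mu([\theta_c,\theta_c+s])\sim\frac{4A}{3\pi}\,s^{3/2}\quad(s\downarrow0),\qquad\qquad \chi(\theta)\sim\frac{A}{\sqrt{\theta_c-\theta}}\quad(\theta\to\theta_c).$$
*The second formula holds for complex $\theta$ in every sector $|\arg(\theta_c-\theta)|\le\pi-\eta$ with $\eta>0$. Moreover, the zero-field Ursell functions (joint cumulants of the spins) satisfy*
$$\sum_{x_2,\dots,x_{2n}}u_{2n}(0,x_2,\dots,x_{2n})\sim(-1)^{n-1}\frac{2A}{\sqrt\pi}\,(2n)!\,(2n)^{-5/2}\,\theta_c^{3/2-2n}\qquad(n\to\infty).$$

For the next result let $G(x)=\langle\sigma_0;\sigma_x\rangle$ be the truncated two-point function in the field $i\theta$. Define the correlation length by $\xi^2=1+\chi^{-1}\sum_x|x|^2G(x)$.

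**Theorem 2.** *For either model, any $d\ge1$ and any $\beta\in(0,\beta_c)$:*

*(i) $\chi(\theta)\ge(2(\theta_c-\theta))^{-1/2}$ for $0\le\theta<\theta_c$. Hence $\limsup_{s\downarrow0}s^{-3/2}\mu([\theta_c,\theta_c+s])>0$.*

*(ii) If $d\le5$, the mean-field laws $\chi=O((\theta_c-\theta)^{-1/2})$ and $\xi=O((\theta_c-\theta)^{-1/4})$ cannot both hold.*

Theorem 1 is the statement $\sigma=1/2$ for the distribution function of $\mu$. We do not prove that $\mu$ has a density. For the nearest-neighbour model with $7\le d<N_0/2$, the range $\beta\le\beta_0(d)$ remains open.

### 1.4 Method

The plan comes from Hara and Slade's analysis of percolation in a complex magnetic field [HS]. There, differentiating in the field attaches a tail to a cluster. Cutting off the tail gives a factor of the susceptibility times a vertex, and the vertex converges at the singularity. So $(\chi^{-2})'$ has a nonzero limit, which forces a square-root singularity. They also observe that the square diagram, which diverges for $6<d\le8$, should be harmless because it comes with a factor of order $1/\chi$ [HS, §1.6].

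We carry out this plan at the Yang–Lee edge for the vertex $V=\chi'/\chi^3$. Hara and Slade prove convergence of their vertex by a double lace expansion. We use exact identities and the Cauchy–Schwarz inequality to show that $V$ is almost increasing (Proposition 5). The defect in this inequality also controls the square diagram, which lets us treat case (a) without a large coordination number.

The cluster representation in Section 2 is that of the erratum to [CJN]. Other approaches to mean-field behaviour without the lace expansion include [DMPS] and [BR]. Lemma 7 uses Fourier splitting, as in [Sc].

### 1.5 Results used

Besides the Lee–Yang theorem and Griffiths' inequalities, we use the following.

**(U)** [CJN, Theorem 1, with the erratum; the signs are due to Shlosman [Sh].] For a zero-field Ising ferromagnet on a finite graph, $(-1)^{n-1}u_{2n}(x_1,\dots,x_{2n})$ is nonnegative and nondecreasing in each coupling. The sites need not be distinct.

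**(S)** [ABF] The zero-field susceptibility is finite for $\beta<\beta_c$ and diverges as $\beta\uparrow\beta_c$.

Two further results, both for the nearest-neighbour model with $d\ge5$, are needed only in case (a).

**(IR)** [FSS] At zero field, $0\le\hat G(k)\le K_d|k|^{-2}$ for $k\in[-\pi,\pi]^d$ and $\beta_c/2\le\beta<\beta_c$.

**(M)** [AF] At $\beta_c$, the magnetization in a real field $h>0$ is at most $K_dh^{1/3}$.

The letters $K$ and $c$ denote positive constants whose values may change. Integrals over $k$, and volumes $|S|$ of subsets of the torus, use normalized Haar measure.

## 2. Identities in finite volume

Fix a finite $\Lambda$ and give each site its own field $i\theta_x$. Put $F=-\log Z_\Lambda$ and $\partial_x=\partial/\partial\theta_x$. Subscripts on $F$ denote derivatives, and a prime denotes $\sum_z\partial_z$. Set
$$m_x=F_x,\qquad G_{xy}=F_{xy},\qquad g_x=G_{xx},\qquad\chi_x=m_x'.$$
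Thus $\langle\sigma_x\rangle=im_x$ and $\langle\sigma_x;\sigma_y\rangle=G_{xy}$. A superscript $U$ refers to the system on $\Lambda\setminus U$; its derivatives in $\theta_x$ vanish for $x\in U$.

Since $\partial_x^2Z=-Z$ and $\partial Z/\partial J_{xy}=-\partial_x\partial_yZ$,
$$g_x=1+m_x^2,\qquad g_x^U=\mathbf 1_{x\notin U}+(m_x^U)^2,\qquad\frac{\partial F}{\partial J_{xy}}=m_xm_y-G_{xy}.\tag{2.1}$$

Call a power series in the fields *positive* if all its coefficients are nonnegative. By (U), $F-F(0)$ is positive, and its coefficients increase with the couplings. Deleting a site $u$ amounts to setting its couplings to zero and dropping the positive series $-\log\cos\theta_u$. So the coefficients also increase with $\Lambda$.

On constant fields, $F$ is analytic for $|\theta|<\alpha_\Lambda$. By positivity, its Taylor series converges in the polydisc $\max_x|\theta_x|<\alpha_\Lambda$. So does the series of any system with fewer sites or smaller couplings. All identities below hold in this polydisc.

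All inequalities are evaluated at a constant field $\theta\in[0,\alpha_\Lambda)$. There every field derivative of $F$ is nonnegative and nondecreasing in $\theta$, $\Lambda$ and the couplings. We call this *monotonicity*. In particular,
$$g_x^U\ge g_*:=\cos^{-2}\theta\ge1\qquad(x\notin U).$$

For $C\subset\Lambda$ define the positive series
$$\delta_z(C)=m_z-m_z^C,\qquad\ell_z(C)=\mathbf 1_{z\in C}+\delta_z(C)^2,\qquad\Delta=\sum_z\delta_z,\qquad L=\sum_z\ell_z.$$
Note that $\ell_z(C)\le g_z$, with equality when $z\in C$.

**Lemma 3.** *For $x,y\in\Lambda$ there is a measure $\nu_{xy}$ on sets $C\supset\{x,y\}$ whose weights are positive series and which has the following properties. Writing $\nu_{xy}[f]=\sum_C\nu_{xy}(C)f(C)$,*
$$\nu_{xy}[1]=G_{xy},\qquad2\nu_{xy}[\delta_z]=F_{xyz},\tag{2.2}$$
$$\nu_{xy}[\ell_a]=G_{xa}G_{ay},\tag{2.3}$$
$$2\nu_{xy}[\Delta\,\ell_a+\delta_a\delta_a']=(G_{xa}G_{ay})',\tag{2.4}$$
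$$\nu_{xy}[\ell_a\ell_v]\le G_{xa}G_{av}G_{vy}+G_{xv}G_{va}G_{ay}+F_{xav}F_{avy},\tag{2.5}$$
$$F_{xyzw}\ge2\big(\nu_{xy}[\delta_z\delta_w]+\nu_{xz}[\delta_y\delta_w]+\nu_{xw}[\delta_y\delta_z]\big).\tag{2.6}$$

At zero field, (2.3) is the familiar consequence of the switching lemma [A].

*Proof.* **The measure.** Let $\mathbb E$ be the uniform average over two spin configurations $\sigma,\tilde\sigma$. Put $s=(\sigma+\tilde\sigma)/2$ and $t=(\sigma-\tilde\sigma)/2$. The pairs $(s_x,t_x)$ are independent and uniform on $\{(\pm1,0),(0,\pm1)\}$. Define
$$\langle\!\langle f\rangle\!\rangle=Z_\Lambda^{-2}\,\mathbb E\Big[f\exp\Big(2\sum_{\{u,v\}}J_{uv}(s_us_v+t_ut_v)+2i\sum_u\theta_us_u\Big)\Big].$$
Then $\langle\!\langle e^{2ih\cdot t}\rangle\!\rangle=\exp(2F(\theta)-F(\theta+h)-F(\theta-h))$. Comparing terms of order two and four in $h$ gives
$$2\langle\!\langle t_xt_y\rangle\!\rangle=G_{xy},\qquad4\langle\!\langle t_xt_yt_zt_w\rangle\!\rangle=\sum\nolimits_3G_{xy}G_{zw}-\tfrac12F_{xyzw}.\tag{2.7}$$
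Here $\sum_3$ runs over the three choices of a partner for $x$ among $y,z,w$.

Write $e^{2J_{uv}t_ut_v}=1+f_{uv}$ and expand the product as a sum over graphs on $\Lambda$. For a list $\mathbf x$ of marked sites in $C$, let
$$W_{\mathbf x}(C)=\sum_{H}\mathbb E\Big[\prod_{x\in\mathbf x}t_x\prod_{uv\in H}f_{uv}\Big],$$
where $H$ runs over connected graphs with vertex set $C$. Expanding in monomials shows that $W_{\mathbf x}(C)\ge0$. It vanishes if the list has odd length.

On a component that contains a marked site, the integrand vanishes unless $t\ne0$, and hence $s=0$, at every site. Such a component therefore decouples from its complement. With $\rho(C)=(Z_{\Lambda\setminus C}/Z_\Lambda)^2=e^{2(F-F^C)}$, we obtain $G_{xy}=\nu_{xy}[1]$ for
$$\nu_{xy}(C)=2W_{xy}(C)\rho(C).$$
The factor $W_{xy}$ does not depend on the fields, and $\partial_z\rho=2\delta_z\rho$. This proves (2.2).

**Four marked sites.** These lie in one component, or in two components containing two marks each. Dropping the first case gives
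$$4\langle\!\langle t_xt_yt_zt_w\rangle\!\rangle\ge\sum\nolimits_3\nu_{xy}[G^C_{zw}].$$
Since $G_{zw}-G^C_{zw}=\partial_w\delta_z$, (2.7) yields $F_{xyzw}\le2\sum_3\nu_{xy}[\partial_w\delta_z]$. On the other hand, differentiating (2.2) gives
$$3F_{xyzw}=\sum\nolimits_3\nu_{xy}[4\delta_z\delta_w+2\partial_w\delta_z].$$
Together these prove (2.6).

**A differential operator.** Let $\mathcal L_a=\frac12\partial_a^2-m_a\partial_a$. (Operators of this form generate the Polchinski flow; see [BBD].) It satisfies
$$\mathcal L_a(f_1f_2)=f_1\mathcal L_af_2+f_2\mathcal L_af_1+\partial_af_1\,\partial_af_2.$$
Differentiating the first two identities of (2.1) gives
$$\mathcal L_am_z=0,\qquad\mathcal L_a\delta_z=\delta_aG^C_{az},\qquad\mathcal L_aG_{xy}=G_{xa}G_{ay}.$$
Also $\partial_a\delta_a=g_a-g_a^C=\mathbf 1_{a\in C}+2m_a\delta_a-\delta_a^2$. Therefore
$$\mathcal L_a\rho=(2\delta_a^2+\partial_a\delta_a-2m_a\delta_a)\rho=\ell_a\rho.$$
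Applying $\mathcal L_a$ to $\nu_{xy}[1]=G_{xy}$ proves (2.3). Differentiating (2.3) proves (2.4).

Finally apply $\mathcal L_v$ to (2.3). The right side becomes the right side of (2.5). On the left,
$$\mathcal L_v(\ell_a\rho)=\big(\ell_a\ell_v+2\delta_v\partial_v\ell_a+2\delta_a\delta_vG^C_{av}+(\partial_v\delta_a)^2\big)\rho\ge\ell_a\ell_v\rho.$$
This proves (2.5). ∎

The next lemma cuts off the tail.

**Lemma 4.** *For all $C\subset\Lambda$ and $z\in\Lambda$,*
$$\delta_z(C)\le g_*^{-1}\sum_{v\in C}m_vG_{vz},\qquad\delta_z'(C)\le g_*^{-1}\sum_{v\in C}(m_vG_{vz})'.$$

*Proof.* By (2.1), $F_{vvz}=2m_vG_{vz}$. So (2.2) with $x=y=v$ gives
$$m_vG_{vz}-g_v\,\delta_z(\{v\})=\nu_{vv}\big[m_z^{\{v\}}-m_z^C\big].\tag{2.8}$$
The right side is a positive series. Hence $g_v\delta_z(\{v\})\le m_vG_{vz}$ and $g_v\delta_z'(\{v\})\le(m_vG_{vz})'$. Now delete the sites of $C$ one at a time, apply these bounds in each remaining system, and use monotonicity. ∎

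## 3. Infinite volume, and the proof of Theorem 2

### 3.1 A lower bound on the susceptibility

Let $\bar\chi_\Lambda=\max_x\chi_x$. By (2.3), $\nu_{xy}[\mathbf 1_{v\in C}]\le G_{xv}G_{vy}/g_v$. Lemma 4 and $2m_v\le g_v$ now give an analogue of the tree-graph bound of [AN]:
$$\chi_x'=2\sum_y\nu_{xy}[\Delta]\le\sum_vG_{xv}\,\frac{2m_v}{g_v}\,\chi_v^2\le\bar\chi_\Lambda^3.$$
The Lee–Yang product gives
$$|\Lambda|^{-1}\sum_x\chi_x=\int\sin^{-2}(\zeta-\theta)\,\mu_\Lambda(d\zeta),\tag{3.1}$$
so $\bar\chi_\Lambda\to\infty$ as $\theta\uparrow\alpha_\Lambda$. Integrating the differential inequality yields
$$\bar\chi_\Lambda(\theta)^{-2}\le2(\alpha_\Lambda-\theta).\tag{3.2}$$
At $\theta=0$, this and (S) show that $\theta_c>0$.

Fix $\theta\in[0,\theta_c)$. The right side of (3.1) is at most $\sin^{-2}(\theta_c-\theta)$. As $\Lambda\uparrow\mathbb Z^d$, all Taylor coefficients of the field derivatives of $F$ increase to translation-invariant limits. We write $m$, $g=1+m^2$ and $G(y-x)$ for the limits of $m_x$, $g_x$ and $G_{xy}$.

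Most sites of a large box are far from its boundary. So by monotonicity the left side of (3.1) tends to $\sum_yG(y)$, and this sum equals the function $\chi$ of (1.1). It is a positive series converging on $[0,\theta_c)$. By Tonelli's theorem,
$$m'=\chi,\qquad G'(y)=\sum_zF_{0yz},\qquad\chi''=\sum_{y,z,w}F_{0yzw},$$
and all of these are finite.

Since $\chi\ge\bar\chi_\Lambda$, (3.2) proves the first claim of Theorem 2(i). If $\mu([\theta_c,\theta_c+s])$ were $o(s^{3/2})$, integration by parts in (1.1) would give $\chi=o((\theta_c-\theta)^{-1/2})$. This proves the second claim.

### 3.2 The limit of the cluster measures

For fixed finite $C$, the quantities $\delta_z$ and $\delta_z'$ converge as $\Lambda\uparrow\mathbb Z^d$. By Lemma 4 and dominated convergence, so do $\Delta$, $L$ and $\sum_a\delta_a\delta_a'$. These three are at most $K|C|$, with $K$ independent of $\Lambda$.

The factor $\rho(C)$ converges at $\theta=0$ by Griffiths' inequalities. It then converges for all $\theta<\theta_c$, because $(\log\rho)'=2\Delta$. Thus $\nu_{0y}(C)$ converges.

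Let $B_n$ be the box of radius $n$. Uniformly in $\Lambda$,
$$\sum_y\nu_{0y}\big[|C|^2\mathbf 1_{C\not\subset B_n}\big]=\sum_{y,a,v}\nu_{0y}\big[\mathbf 1_{a,v\in C}\mathbf 1_{C\not\subset B_n}\big]\longrightarrow0\qquad(n\to\infty).$$
Indeed, each term is at most $\chi\sum_{u\notin B_n}G(u)$ by (2.3). It is also at most the infinite-volume right side of (2.5), whose sum over $y,a,v$ is $2\chi^3+\|G'\|_2^2<\infty$.

So Lemmas 3 and 4, and the sums of their formulas over sites, pass to the limit. Put
$$\nu=\sum_y\nu_{0y},\qquad\mathcal E=\nu\Big[\sum_a\delta_a\delta_a'\Big],$$
and write $G^{*n}$ for convolution powers. We obtain
$$\nu[1]=\chi,\qquad2\nu_{0y}[\Delta]=G'(y),\qquad\nu_{0y}[L]=G^{*2}(y),\tag{3.3}$$
$$6\nu[\Delta^2]\le\chi'',\qquad\nu[\Delta L]=\chi\chi'-\mathcal E,\qquad\nu[L^2]\le2\chi^3+\|G'\|_2^2.\tag{3.4}$$
For even $f\ge0$, (2.5) also gives
$$g^2\,\nu\Big[\sum_{a,v\in C}f(a-v)\Big]\le\sum_xf(x)\big(2\chi^2G(x)+G'(x)^2\big).\tag{3.5}$$

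Set $\Gamma=G/g$ and $\kappa=g/g_*\in[1,g]$. Lemma 4 gives $\Delta\le m\chi|C|/g_*$, and $|C|\le L/g$. Using (3.3), $\Gamma\le\Gamma^{*2}$ and $m^2\le g$, we get
$$G'\le2\kappa m\chi\,\Gamma^{*2},\qquad(mG)'/g_*\le3\kappa^2\chi\,\Gamma^{*2}.\tag{3.6}$$
Lemma 4 then becomes
$$\delta_z(C)\le\kappa m\sum_{v\in C}\Gamma(z-v),\qquad\delta_z'(C)\le3\kappa^2\chi\sum_{v\in C}\Gamma^{*2}(z-v).\tag{3.7}$$

### 3.3 Proof of Theorem 2(ii)

By (2.2), (2.3) and Cauchy–Schwarz,
$$F_{xyz}\le2\sqrt{G_{xy}G_{yz}G_{zx}}.$$
This is an analogue of Gladkov's percolation inequality [G], whose role in hyperscaling is explained in [H].

Young's inequality gives $\chi'\le2(\sum_xG(x)^{3/4})^2$. Let $q(x)=1+|x|^2/\xi^2$. For $d\le5$, Hölder's inequality gives
$$\sum G^{3/4}\le\Big(\sum Gq\Big)^{3/4}\Big(\sum q^{-3}\Big)^{1/4}\le K\chi^{3/4}\xi^{d/4}.$$
Thus $-(\chi^{-1/2})'\le K\xi^{d/2}$. If $\xi=O((\theta_c-\theta)^{-1/4})$, integrating up to $\theta_c$ gives $\chi\ge c(\theta_c-\theta)^{-(2-d/4)}$. Since $2-d/4\ge3/4$, the claim follows. ∎

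## 4. The vertex is almost increasing

For $0<\theta<\theta_c$ define
$$V=\frac{\chi'}{\chi^3},\qquad P=\frac G\chi,\qquad Q=\frac{G'}{\chi'},\qquad\square=G^{*4}(0)=\int\hat G^4\ge1.$$
Here $\square$ is the square diagram, and $P,Q$ are even probability distributions on $\mathbb Z^d$.

We use $\tau=\log\chi$ as the parameter and denote $d/d\tau$ by a dot. Then $\dot P=Q-P$, and $\tau\to\infty$ as $\theta\uparrow\theta_c$. From (3.6),
$$V\le2m,\qquad Q\le\frac{2m}V\,P*P.\tag{4.1}$$

**Proposition 5.** *In every dimension, for $0<\theta<\theta_c$,*
$$\frac{d}{d\tau}\log V\ \ge\ \|Q-P*P\|_1^2-60\,\frac mV\,\frac{\square^{7/4}}\chi.$$

*Proof.* Let $Y=\Delta-\frac{\chi'}{2\chi^2}L$. By (3.3), $(Q-P*P)(y)=2\nu_{0y}[Y]/\chi'$. Cauchy–Schwarz and (3.4) give
$$\frac32\|Q-P*P\|_1^2\le\frac{6\chi}{\chi'^2}\,\nu[Y^2]\le\Big(\frac{\chi\chi''}{\chi'^2}-3\Big)+\frac{6\mathcal E}{\chi\chi'}+\frac{3\|G'\|_2^2}{2\chi^3}.$$
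The bracket equals $\frac d{d\tau}\log V$. It remains to bound the last two terms.

Since $\kappa\le g$ and $2m\le g$, (3.6) and (3.7) imply
$$G'\le\chi G^{*2},\qquad\delta_z\le m\sum_{v\in C}G(z-v),\qquad\delta_z'\le3\chi\sum_{v\in C}G^{*2}(z-v).$$
So $\|G'\|_2^2\le\chi^2\square$. Also $\|G^{*3}\|_\infty\le\int|\hat G|^3\le\square^{3/4}$. Hence (3.5) with $f=G^{*3}$ gives
$$\mathcal E\le3m\chi^3\sum_xG^{*3}(x)\big(2G(x)+G^{*2}(x)^2\big)\le9m\chi^3\square^{7/4}.$$
The last two terms therefore total at most $(54m/V+3/2)\square^{7/4}/\chi$. Since $m/V\ge1/2$, the result follows. ∎

**Corollary 6.** *Suppose that, as $\theta\uparrow\theta_c$, $m$ is bounded, $V$ is bounded away from zero, and $\square=O(\chi^{0.56})$. Then $\chi\sim A(\theta_c-\theta)^{-1/2}$ as $\theta\uparrow\theta_c$, for some $A\in(0,\infty)$.*

*Proof.* Since $0.56\cdot\frac74=0.98$, we have $\frac d{d\tau}\log V\ge-Ke^{-0.02\tau}$ for large $\tau$. So $\log V-50Ke^{-0.02\tau}$ is nondecreasing. It is bounded above by (4.1). Hence $V$ has a limit $V_c\in(0,\infty)$. As $(\chi^{-2})'=-2V$ and $\chi\to\infty$, the claim holds with $A=(2V_c)^{-1/2}$. ∎

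## 5. Control of the square diagram

If $Q=P*P$ exactly, then $P$ spreads diffusively to scale $\sqrt\chi$. We need a version of this fact that tolerates errors.

Call a measurable subset $B$ of the torus *thin* if, for almost every $k$, at most $2^{d-7}$ of the points of $k+\{0,\pi\}^d$ lie in $B$. These points all have the same double. So for thin $B$ and measurable $S$,
$$|\{k\in B:2k\in S\}|\le2^{-7}|S|.\tag{5.1}$$

For almost every $k$, the points of $k+\{0,\pi\}^d$ realize each sign pattern of $(\cos k_j)_{j\le d}$ exactly once. This gives two examples.

- The set $\{k:\cos k_j>0\text{ for all }j\}$ is thin when $d\ge7$.
- The set $\{\hat D>3/4\}$ is thin for the spread-out model with $d\ge7$, and for the nearest-neighbour model with $d\ge39$.

For the spread-out model, $\cos k_j\le0$ bounds the $j$th Dirichlet kernel by $\sqrt2$ in absolute value. This forces $\hat D(k)\le\sqrt2/3$, so the second set lies in the first. For the nearest-neighbour model, $\hat D>3/4$ requires more than $3d/4$ positive cosines. By Hoeffding's inequality, the fraction of such patterns is at most $e^{-d/8}\le2^{-7}$.

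**Lemma 7.** *Given $K_0\ge1$ and $\eta_0>0$, there are $\epsilon_0>0$ and $K_1<\infty$, independent of $d$, with the following property.*

*For $\tau\in[\tau_1,\tau_2]$ let $P_\tau,Q_\tau$ be even probability distributions on $\mathbb Z^d$, with $P$ absolutely continuous in $\ell^1$. Suppose that, for almost every $\tau$,*
$$\dot P=Q-P,\qquad Q\le K_0\tilde Q,$$
*where either $\tilde Q=P*P$, or $\tilde Q=P*P*D$ and $\hat P\ge0$. Put $\Phi=\int\hat P^4$ and $\omega=\|Q-\tilde Q\|_1$.*

*(i) We have $\dot\Phi\le4K_0\Phi$.*

*(ii) Suppose also that $\{\hat P_{\tau_1}>1-\eta_0\}$ is thin, and that $\int\omega\,d\tau\le\epsilon_0$ on every subinterval of length at most $1$. Then*
$$\Phi(\tau_2)\le K_1e^{-3.45(\tau_2-\tau_1)}\Phi(\tau_1).$$

*Proof.* We have
$$\dot\Phi=4(P^{*3}*Q)(0)-4\Phi\le4K_0\int\hat P^4\max(\hat P,0)-4\Phi.\tag{5.2}$$
This proves (i).

For fixed $k$, the function $z(\tau)=\hat P_\tau(k)$ satisfies $\dot z\le z^2-z+\omega$. Let $\psi_s$ be the flow of $\dot z=z^2-z$ on $[-1,1]$. It preserves order, and the vector field has Lipschitz constant $3$. By Gronwall's inequality,
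$$z(\tau+s)\le\psi_s(z(\tau))+e^{3s}(s+1)\epsilon_0.$$

Put $s_0=1.4$. The derivative of $\psi_{s_0}$ at its fixed point $1$ is $e^{s_0}>4$. So we can choose $0<\eta\le\min(\eta_0,1/(10K_0))$ with $\psi_{s_0}(1-\eta/4)<1-\eta$. Next choose $M$ with $\psi_M(1-\eta)<\eta$. Finally choose $\epsilon_0$ so small that, for times in $[\tau_1,\tau_2]$,
$$z(\tau)\le1-\eta/4\ \Longrightarrow\ z(\tau+s_0)\le1-\eta,\tag{5.3}$$
$$z(\tau)\le1-\eta\ \Longrightarrow\ z(\tau+s)\le\eta\quad\text{for }M\le s\le M+s_0.\tag{5.4}$$

Let $S_n=\{\hat P_{\tau_1+ns_0}>1-\eta\}$. Every even probability distribution satisfies $1-\hat P(2k)\le4(1-\hat P(k))$. So by (5.3), $k\in S_{n+1}$ implies both $k\in S_n$ and $2k\in S_n$. In particular, every $S_n$ lies in the thin set $S_0$. By (5.1) and Markov's inequality,
$$|S_n|\le2^{-7n}|S_0|\le2\cdot2^{-7n}\Phi(\tau_1).$$

For $\tau\ge\tau_1+M$, (5.4) shows that $\{\hat P_\tau>\eta\}\subset S_n$ with $n=\lfloor(\tau-\tau_1-M)/s_0\rfloor$. Note that $(7\log2)/s_0=5\log2>3.45$. Splitting the integral in (5.2) at the level $\eta$ gives
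$$\dot\Phi\le-3.6\,\Phi+Ke^{-3.45(\tau-\tau_1)}\Phi(\tau_1).$$
Integrate this, using (i) for times before $\tau_1+M$. ∎

In our applications, $\square=\chi^4\Phi$.

## 6. The nearest-neighbour model near $\beta_c$

We verify the hypotheses of Corollary 6 in case (a). Fix $d\ge7$ and let $\beta\in[\beta_c/2,\beta_c)$. Constants in this section depend only on $d$. Write $\chi_0=\chi(0)$. By (S), we may take $\chi_0$ as large as we wish by choosing $\beta_0(d)$ close to $\beta_c$.

**Step 1: zero field.** By (IR), $\hat G^4\le\chi_0^{0.55}(K|k|^{-2})^{3.45}$. This is integrable because $6.9<d$. Thus $\Phi\le K\chi_0^{-3.45}$ at $\theta=0$.

Next we combine the Lee–Yang product with the critical isotherm, as in [BCS]. The mean magnetization of $\Lambda$ in a real field $h>0$ is
$$\frac1{|\Lambda|}\sum_\zeta\frac{2h}{\zeta^2+h^2}\ge\frac1{|\Lambda|}\sum_\zeta\Big(\frac{2h}{\zeta^2}-\frac{2h^3}{\zeta^4}\Big),$$
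where $\zeta$ runs over all positive zeros of $Z_\Lambda$. The right side is the cubic Taylor polynomial of the left side. Let $\Lambda\uparrow\mathbb Z^d$. Griffiths' inequalities and (M) give
$$\chi_0h-\chi''(0)h^3/6\le K_dh^{1/3}.$$
Taking $h=(2K_d/\chi_0)^{3/2}$ yields
$$\chi''(0)\ge c\chi_0^4.\tag{6.1}$$

**Step 2: the first doubling of $\chi$.** Define $\theta_1$ by $\chi(\theta_1)=2\chi_0$. Let $m_1,V_1,\tau_1$ be the values of $m,V,\tau$ at $\theta_1$.

On $(0,\theta_1]$ we have $\chi'\ge\theta\chi''(0)$ and $m\le2\chi_0\theta$. So (6.1) gives $V\ge cm$ there. This interval has length $\log2$ in the parameter $\tau$. By (4.1) and Lemma 7(i),
$$\Phi(\tau_1)\le K\chi_0^{-3.45}.\tag{6.2}$$

By positivity of the series for $\chi$, we have $\chi_0\ge\chi''(0)\theta_1^2/2$. So $\theta_1\le K\chi_0^{-3/2}$, and hence $m_1\le K$. Also $V\le2m$ means $-(1/\chi)'\le(m^2)'$, which gives $m_1^2\ge1/(2\chi_0)$. In summary,
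$$V_1\ge cm_1,\qquad(2\chi_0)^{-1/2}\le m_1\le K.\tag{6.3}$$

**Step 3: a continuity argument.** Suppose that
$$V\ge V_1/2\quad\text{and}\quad\square\le\chi^{0.56}\qquad\text{on }[\tau_1,\tau_2].\tag{6.4}$$
For large $\chi_0$, both inequalities are strict at $\tau_1$, by (6.2). We show that they are strict at $\tau_2$.

We have $\dot m=1/(V\chi)\le2e^{-\tau}/V_1$. By (6.3), it follows that
$$m\le m_1+\frac1{V_1\chi_0}\le Km_1.$$
Consequently, on $[\tau_1,\tau_2]$,
$$g\le K,\qquad m/V\le K,\qquad V\le2m\le KV_1,\qquad Q\le K_0\,P*P,$$
with $K_0$ depending only on $d$.

Put $\omega=\|Q-P*P\|_1$. Integrating Proposition 5 gives
$$\int_{\tau_1}^{\tau_2}\omega^2\,d\tau\le\log\frac{V(\tau_2)}{V_1}+K\chi_0^{-0.02}.$$
This has two consequences. First, $V(\tau_2)\ge\frac34V_1$ when $\chi_0$ is large. Second, $\int_{\tau_1}^{\tau_2}\omega^2\,d\tau\le K$.

We next check the thinness hypothesis of Lemma 7 at every time. By (2.3) and $\ell_a\le g$, we have $G(x)G(y)\le gG(x+y)$. For a unit vector $e_j$, monotonicity gives $G(e_j)\ge\tanh(\beta/2d)\ge c$. Hence $P(x)\le KP(x+e_j)$. Average the inequality
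$$1-\cos k_j\le2(1-\cos k\cdot x)+2(1-\cos k\cdot(x+e_j))$$
against $P(x)$. This gives $1-\cos k_j\le K(1-\hat P(k))$. So for some $\eta_0=\eta_0(d)$, all the $\cos k_j$ are positive on $\{\hat P_\tau>1-\eta_0\}$, and this set is thin.

Take $\epsilon_0$ from Lemma 7. Divide $[\tau_1,\tau_2]$ into unit intervals, the last possibly shorter. Call one *bad* if the integral of $\omega$ over it exceeds $\epsilon_0/2$. By Cauchy–Schwarz, at most $K/\epsilon_0^2$ intervals are bad.

Apply Lemma 7(i) on each bad interval, and Lemma 7(ii) on each maximal run of the others. The number of applications is bounded in terms of $d$. With (6.2), this gives $\Phi\le K\chi^{-3.45}$ at $\tau_2$. Thus $\square\le K\chi^{0.55}<\chi^{0.56}$ when $\chi_0$ is large.

By continuity, (6.4) holds for all $\tau_2\ge\tau_1$, and so does $m\le Km_1$. Corollary 6 applies.

## 7. Large coordination number

We now verify the hypotheses of Corollary 6 in case (b). Constants in this section are absolute, and we take $N_0\ge78$.

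We follow a path with two legs, writing $b$ for the current inverse temperature. On the first leg, $\theta=0$ and $b$ increases from $0$ to $\beta$. On the second, $b=\beta$ and $\theta$ increases from $0$ towards $\theta_c$. Put
$$p=bg,\qquad X=\chi/g,\qquad T=\|\Gamma^{*3}-\mathbf 1_0\|_\infty+\sum_{x\ne0}\Gamma^{*2}(x)^3,$$
where $\mathbf 1_0$ is the indicator of the origin. At the start, $p=T=0$ and $X=1$.

For a small absolute constant $\epsilon$, consider the hypothesis
$$p\le2,\qquad T\le\epsilon.\tag{H}$$
Since $\mathbf 1_0\le\Gamma\le\Gamma^{*2}\le\Gamma^{*3}$, it implies
$$\sup_{x\ne0}\Gamma^{*2}(x)\le\epsilon,\qquad\sum_{x\ne0}\Gamma(x)^2\le\sum_{x\ne0}\Gamma(x)\Gamma^{*2}(x)\le\epsilon.\tag{7.1}$$

### 7.1 Local estimates

**Lemma 8.** *If $\epsilon$ is small, (H) implies $\kappa\le9$, $p\le3/2$, and*
$$pD(x)/162\le\Gamma(x)\le2p\,(D*\Gamma)(x)\qquad(x\ne0).$$

*Proof.* In finite volume, multiply all couplings at a site $v$ by $s\in[0,1]$. By (2.1), $\partial m_v/\partial J_{uv}=g_vm_u-m_vG_{uv}$. At $s=0$ we have $m_v=\tan\theta_v$. Hence
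$$\arctan m_v=\theta_v+\int_0^1\sum_ubD(u-v)\Big(m_u-\frac{m_vG_{uv}}{g_v}\Big)_s\,ds,\tag{7.2}$$
where the bracket is evaluated in the modified system. We use this identity three times. Each time we apply monotonicity and then let $\Lambda\uparrow\mathbb Z^d$.

First, (7.2) gives $\theta\le\arctan m\le\theta+bm$. So $\cos\theta\le g^{-1/2}+bm$, and $\sqrt\kappa=\sqrt g\cos\theta\le1+p\le3$.

Second, differentiate (7.2) in $\theta_x$ with $x\ne v$. We have
$$-\partial_x\frac{m_vG_{uv}}{g_v}\le\frac{2m_v^2G_{uv}G_{vx}}{g_v^2}\le\frac{2G_{uv}G_{vx}}{g_*}.$$
With $v=0$ this gives $\Gamma(x)\le p(D*\Gamma)(x)+2p\kappa\epsilon\,\Gamma(x)$, which proves the upper bound on $\Gamma$.

Third, apply the prime to (7.2). In the modified system, $\chi_u$ is at least $\chi_u^{\{v\}}$. By (3.7), the limit of the latter is at least $\chi-3\kappa^2\chi\Gamma^{*2}(u-v)$. By (3.6), the derivative of $m_vG_{uv}/g_v$ is at most $3\kappa^2\chi\Gamma^{*2}(u-v)$. Therefore $X\ge pX(1-6\kappa^2\epsilon)$, and $p\le3/2$.

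For the lower bound on $\Gamma$, compare with the system $\{0,x\}$, whose coupling is $J=bD(x)\le1$. In that system $G_{0x}=\sinh J\cosh J/Z^2$ and $0<Z\le\cosh J\cos^2\theta$. Hence
$$G(x)\ge g_*^2\tanh J\ge g^2bD(x)/162.\qquad∎$$

### 7.2 Approximate factorization

On both legs let $Q=dG/d\chi$; on the second leg this agrees with Section 4. Let $\tilde Q=P*P*D$ on the first leg and $\tilde Q=P*P$ on the second. On the first leg $G$ is a covariance, so $\hat P\ge0$.

**Lemma 9.** *$G$ is continuous in $\ell^1$ along the path. If $\epsilon$ is small, then on any initial segment where (H) holds, $\chi$ is strictly increasing, $P$ is absolutely continuous in $\tau=\log\chi$, and almost everywhere*
$$\dot P=Q-P,\qquad Q\le18\tilde Q,\qquad\|Q-\tilde Q\|_1\le K\epsilon.$$
*On the second leg of such a segment, $V\ge m/g^2$.*

*Proof.* **First leg.** By (2.1) and (2.2),
$$\frac{\partial m_x}{\partial J_{uv}}=m_vG_{xu}+m_uG_{xv}-F_{xuv}=\nu_{xu}[m_v^C]+\nu_{xv}[m_u^C].$$
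Differentiating in $\theta_y$ at zero field gives
$$\partial_bG(y)=\sum_{u,v}D(u-v)\,\nu_{0u}[G^C_{vy}]\le(G*D*G)(y).$$
This passes to infinite volume in integrated form, by dominated convergence. In particular, $G$ is Lipschitz in $b$ with values in $\ell^1$.

At zero field, Lemma 4 gives $\sum_yG^C_{vy}\ge\chi-\chi\sum_{a\in C}G(a-v)$. By (2.3) and (7.1),
$$\partial_b\chi\ge\chi^2\big(1-(D*G^{*2})(0)\big)\ge(1-\epsilon)\chi^2.$$
Thus $Q\le\tilde Q/(1-\epsilon)$. Since $Q$ and $\tilde Q$ are probability distributions, the claims follow.

**Second leg.** Here $G$ is a convergent positive series in $\theta$, so only the inequalities need proof. Put
$$\gamma=m\chi/g,\qquad I(C)=\sum_{a,v\in C,\ a\ne v}\Gamma^{*2}(a-v).$$
We show that $\Delta$ is close to $\gamma|C|$ and that $L$ is close to $g|C|$.

For finite $U$ and $v\notin U$, let $\Delta^U(v)=\sum_z(m_z^U-m_z^{U\cup\{v\}})$. Sum (2.8) over $z$, in the system with $U$ deleted. Bound its right side using Lemma 4 and then (2.3). This gives
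$$0\le m_v^U\chi_v^U-g_v^U\Delta^U(v)\le\frac{m\chi}{g_*}\sum_{a\ne v}\frac{G(a-v)^2}{g_*}\le\kappa^2\epsilon\,m\chi.$$

Let $w=\sum_{a\in U}\Gamma^{*2}(a-v)$. By (3.7),
$$0\le1-\frac{m_v^U}m\le\kappa w,\qquad0\le1-\frac{\chi_v^U}\chi\le3\kappa^2w,\qquad0\le\frac g{g_v^U}-1\le\frac{2m\,\delta_v(U)}{g_*}\le2\kappa^2w.$$
Together these bounds give $|\Delta^U(v)-\gamma|\le K\gamma(\epsilon+w)$. Deleting the sites of $C$ one at a time, we obtain
$$\big|\Delta(C)-\gamma|C|\big|\le K\gamma\,\big(\epsilon|C|+I(C)\big).$$
By (3.7) and (7.1), also
$$0\le L(C)-g|C|=\sum_{z\notin C}\delta_z^2\le\kappa^2g\,\big(\epsilon|C|+I(C)\big).$$

By (3.3), $\nu[|C|]\le\chi^2/g$. By (3.5), (3.6) and (H),
$$\nu[I]\le\frac{\chi^2}g\sum_{x\ne0}\Gamma^{*2}(x)\big(2\Gamma(x)+4\kappa^2\Gamma^{*2}(x)^2\big)\le K\epsilon\,\frac{\chi^2}g.$$
Therefore, using (3.3) again,
$$\Big\|G'-\frac{2m\chi^3}{g^2}\,P*P\Big\|_1\le2\nu\Big[\Big|\Delta-\frac\gamma gL\Big|\Big]\le K\epsilon\,\frac{m\chi^3}{g^2}.$$
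It follows that $V=(2m/g^2)(1+O(\epsilon))\ge m/g^2$ and $\|Q-P*P\|_1\le K\epsilon$. Finally, (3.6) gives $Q\le2\kappa\,P*P\le18\,P*P$. ∎

### 7.3 Closing the argument

Take $\epsilon_0$ from Lemma 7 with $K_0=18$ and $\eta_0=1/5184$. Fix $\epsilon$ so small that Lemmas 8 and 9 apply and give $\|Q-\tilde Q\|_1\le\epsilon_0$. Suppose (H) holds on an initial segment of the path. We show that $T\le\epsilon/2$ on that segment.

Let $\tau_*$ be the first time in the segment at which $X=2$, if there is one. At that time, summing the upper bound of Lemma 8 gives $1=X-1\le4p$. The lower bound then gives $P\ge D/1296$. Hence $\{\hat P_{\tau_*}>1-\eta_0\}$ lies in $\{\hat D>3/4\}$ and is thin.

Put $r=\tau-\tau_*$. For $r\ge0$, Lemma 7 gives
$$\Phi\le K_1e^{-3.45r}.\tag{7.3}$$
Since $g$ is nondecreasing, $X\le2e^r$ and $\dot\Gamma\le XQ\le18X\tilde Q$. We also have $\|P^{*4}\|_\infty=\Phi$ and $\|\Gamma^{*3}\|_\infty\le2$. Therefore
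$$\frac d{d\tau}\Gamma^{*3}(x)\le54X^3\Phi,$$
$$\frac d{d\tau}\sum_{x\ne0}\Gamma^{*2}(x)^3\le3\|\Gamma^{*2}\|_2^2\cdot\frac{36}X\|\Gamma^{*3}\|_\infty\le216X^3\Phi.$$
By (7.3), $X^3\Phi\le8K_1e^{-0.45r}$, which is integrable. So there is an absolute $r_0$ such that $T$ increases by at most $\epsilon/4$ after time $\tau_*+r_0$.

Up to that time, or on the whole segment if $\tau_*$ does not exist, we have $X\le X_0:=2e^{r_0}$. Lemma 8 then gives $\|\Gamma-\mathbf 1_0\|_\infty\le4X_0/N$. Since
$$\Gamma^{*3}-\mathbf 1_0=(\Gamma-\mathbf 1_0)*(\mathbf 1_0+\Gamma+\Gamma^{*2}),$$
it follows that
$$T\le\frac{12X_0^3}N+X_0^2\Big(\frac{12X_0^3}N\Big)^2.$$
Choose $N_0$ so that this is at most $\epsilon/4$ for $N\ge N_0$.

Thus (H) improves to $p\le3/2$ and $T\le\epsilon/2$. By continuity, (H) holds on the whole path.

On the second leg we now have $m^2\le g\le2/\beta$ and $V\ge m/g^2$. So $m$ is bounded, and $V$ is bounded away from zero near $\theta_c$. Since $\chi\to\infty$, the time $\tau_*$ exists, and (7.3) gives $\square=O(\chi^{0.55})$. Corollary 6 applies.

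## 8. End of the proof of Theorem 1

In both cases we have shown that $\chi(\theta)\sim A(\theta_c-\theta)^{-1/2}$ for real $\theta\uparrow\theta_c$.

For $\lambda>0$, define a measure on $[0,\infty)$ by
$$\mu^\lambda([0,s])=\lambda^{-3/2}\mu([\theta_c,\theta_c+\lambda s]).$$
The measure $\mu$ is supported in $[\theta_c,\pi-\theta_c]$. On this interval, $\sin^{-2}(\zeta-\theta)-(\zeta-\theta)^{-2}$ is bounded, uniformly for complex $\theta$ near $\theta_c$. By (1.1), for $u>0$ and $\lambda\downarrow0$,
$$\int\frac{\mu^\lambda(ds)}{(s+u)^2}=\lambda^{1/2}\chi(\theta_c-\lambda u)+O(\lambda^{1/2})\longrightarrow\frac A{\sqrt u}=\frac{2A}\pi\int_0^\infty\frac{\sqrt s\,ds}{(s+u)^2}.$$

On compact subsets of $\mathbb C\setminus(-\infty,0]$ we have $|s+u|\ge c(s+1)$. So the left sides are locally uniformly bounded analytic functions of $u$. By Vitali's theorem they converge locally uniformly. Taking $|u|=1$ proves the asymptotics of $\chi$ in sectors.

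All derivatives at $u=1$ converge as well. So all moments of the bounded variable $1/(1+s)$ converge under the finite measures $(1+s)^{-2}\mu^\lambda(ds)$. Hence $\mu^\lambda$ converges vaguely to $\frac{2A}\pi\sqrt s\,ds$. In particular $\mu^\lambda([0,1])\to4A/(3\pi)$, which is the claimed asymptotics of $\mu$.

Finally, use $\sin^{-2}x=\sum_{j\in\mathbb Z}(x+j\pi)^{-2}$ and the symmetry of $\mu$:
$$(-1)^{n-1}\sum_{x_2,\dots,x_{2n}}u_{2n}(0,x_2,\dots,x_{2n})=\chi^{(2n-2)}(0)=2(2n-1)!\int\sum_{j\ge0}(\zeta+j\pi)^{-2n}\mu(d\zeta).$$
The terms with $j\ge1$ are exponentially smaller than the term with $j=0$. Integrating by parts and using the asymptotics of $\mu$ gives
$$\int\zeta^{-2n}\mu(d\zeta)\sim\frac A{\sqrt\pi}\,\theta_c^{-2n}\Big(\frac{\theta_c}{2n}\Big)^{3/2}.$$
This proves the last formula of Theorem 1. ∎
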